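\documentclass[12pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}
\newtheorem{Notation}[Defn]{Notation}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\en}[1]{\vert\!\vert\!\vert #1 \vert\!\vert\!\vert}
\newcommand{\chf}[1]{\mathbf{1}_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\mf}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\ro}[1]{\vert #1 \rangle \langle #1 \vert}
\newcommand{\Falg}{\mathcal{F}_{\mathrm{alg}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rea}{Re}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks[1]

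\title[]{The Peterson--Thom property for the $q$-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $-1 < q < 1$, each diffuse amenable subalgebra of the von Neumann algebra of the $q$-Brownian motion lies in a unique maximal amenable subalgebra. The same holds for the $q$-Gaussian algebra on any number of generators. For $q=0$ this is the Peterson--Thom conjecture, which we obtain without random matrices. First, we construct a partition of unity on the $q$-Fock space out of creation operators. Next, we prove a uniform bound for the Green operator of a completely positive map which commutes with a finite von Neumann algebra. Finally, we deduce that all the amenable extensions of a diffuse subalgebra centralize a single state on the algebra of the $q$-commutation relations.
\end{abstract}

\maketitle

\section{Introduction}
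This paper is motivated by the question, left open by Anshelevich in \cite{Ans}, of the structure of the von Neumann algebras generated by the $q$-L\'{e}vy processes. According to that paper, such an algebra carries a normal tracial state in just two cases: for $q=0$, and for the $q$-Brownian motion of Bo\.{z}ejko and Speicher \cite{BS,BKS}. In the first case, the algebras have since been described in terms of free group factors by Yang \cite{Yang}. In the second case one gets the $q$-Gaussian algebra $\Gamma_q(\mc{H}_0)$ of the real Hilbert space $\mc{H}_0 = L^2(\mf{R}_+)$. Caspers \cite{Cas} showed that for $q \neq 0$ it is not a free group factor, and Ding and Yang \cite{DY} showed that it determines $q$. So its structure cannot be read off from the free case.

The algebras $\Gamma_q(\mc{H}_0)$ with $\dim \mc{H}_0 \geq 2$ are non-amenable factors \cite{Nou,Ric}, and they are strongly solid \cite{Avs,DP,Iso}. For free group factors, much more is known. Peterson and Thom \cite{PT} conjectured that in these factors, two amenable subalgebras with diffuse intersection always generate an amenable algebra. Equivalently, every diffuse amenable subalgebra has a unique maximal amenable extension. This contains both strong solidity and, given Popa's theorem \cite{Pop}, the absorption property of the generator subalgebra. Hayes \cite{Hay} reduced the conjecture to the strong convergence of tensor products of random matrices, which was proved by Belinschi and Capitaine \cite{BelCap} and by Bordenave and Collins \cite{BorCol}. For $q \neq 0$, as far as we know, the property has been established only when $\Gamma_q(\mc{H}_0)$ is known to be a free group factor, that is, for finite $\dim \mc{H}_0$ and $\abs{q}$ small in terms of it \cite{GS}. Particular maximal amenable subalgebras were studied in \cite{PSW} for small $\abs{q}$, and in \cite{BouCar,ACFI} for group algebras.

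Our main result, Theorem~\ref{Thm:Main}, is that \emph{the Peterson--Thom property holds in $\Gamma_q(\mc{H}_0)$ for every $q \in (-1,1)$ and in every dimension, finite or infinite}. The proof takes place on the Fock space and does not use the case $q=0$, so it also gives another proof of the original conjecture.

The argument is guided by the following picture. An infinite amenable group acting freely on a tree preserves at most two ends, and every infinite subgroup preserves the same ones. For measured equivalence relations, statements of this kind go back to Adams \cite{Ada} and Bowen \cite{Bow}. In our setting the ends of a subalgebra are replaced by the states which it centralizes on the algebra generated by the creation operators. Central states were used to study maximal amenability by Boutonnet and Carderi \cite{BouCar}. The main difficulty is to rule out an amenable algebra which preserves only one of the two ends of a subalgebra. On a tree this is done by comparing the numbers of branch points and of leaves. Here there are no points to count, and Theorem~\ref{Thm:Green} takes the place of the counting.

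For free group factors it is also known that the orthogonal complement of a maximal amenable subalgebra is a coarse bimodule \cite{HJK}. We do not obtain this for general $q$, and we do not treat the non-tracial algebras.

\section{Operators on the $q$-Fock space}
Inner products are linear in the first variable, and subalgebras are unital. We fix $q \in (-1,1)$ and put $\theta = \max(\abs{q}, 1/2)$. The letters $c, C$ denote positive constants which depend only on $q$ and on their subscripts, if any.

\subsection{Concatenation}
Let $\mc{H}_0$ be a separable real Hilbert space with orthonormal basis $\set{e_j}$, and $\mc{H}$ its complexification. Let $\mc{H}^n$ be $\mc{H}^{\otimes n}$ with the inner product
\[
\ip{h_1 \ldots h_n}{h_1' \ldots h_n'} = \sum_{\pi \in \mathrm{Sym}(n)} q^{i(\pi)} \prod_{k=1}^n \ip{h_k}{h'_{\pi(k)}},
\]
where $i(\pi)$ counts inversions and tensor signs are omitted. The $q$-Fock space is $\mc{F} = \bigoplus_{n \geq 0} \mc{H}^n$, with $\mc{H}^0 = \mf{C} \Omega$. Denote by $P_n$ the projection onto $\mc{H}^n$, by $\mc{F}_{\geq n}$ the sum of the $\mc{H}^k$ with $k \geq n$, and by $\Falg$ the linear span of the words in the $e_j$. Words with different multisets of letters are orthogonal. We fix an orthonormal basis $B_n \subset \Falg$ of $\mc{H}^n$ adapted to this decomposition.

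Let $m = m_{k,l}: \mc{H}^k \otimes \mc{H}^l \rightarrow \mc{H}^{k+l}$ be the concatenation, and $\ell(u) v = r(v) u = u v$ the left and right creation operators. The anti-unitary $J$ which reverses words in the $e_j$ satisfies $J \ell(u) J = r(J u)$. We use two known estimates: $\norm{m_{k,l}} \leq C$ for all $k,l$ \cite{Boz,Nou}, and $\norm{m_{1,l}^{-1}} \leq C$ for all $l$ \cite[Lemma 4.1]{DN}. The constants do not depend on the dimension. By symmetry, also $\norm{m_{l,1}^{-1}} \leq C$.

The adjoint of the concatenation is
\[
m_{k,n-k}^\ast (h_1 \ldots h_n) = \sum_{I \subset \set{1, \ldots, n},\ \abs{I} = k} q^{\abs{\set{(a,b) \in I \times I^c:\ a > b}}} \, h_I \otimes h_{I^c}.
\]
Sorting the subsets $I$ by the number $i$ of letters taken from the second factor gives, for $k \leq n$,
\begin{equation}
\label{Coproduct}
m_{k,n-k+l}^\ast \, m_{n,l} = \sum_{i=0}^{\min(k,l)} q^{i(n-k+i)} (m_{k-i,i} \otimes m_{n-k+i,l-i}) \, \Phi \, (m_{k-i,n-k+i}^\ast \otimes m_{i,l-i}^\ast),
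\end{equation}
where $\Phi$ exchanges the two middle factors. In particular,
\begin{equation}
\label{Commutation}
\ell(h)^\ast \ell(u) = \ell(\ell(h)^\ast u) + q^k \ell(u) \ell(h)^\ast, \qquad h \in \mc{H},\ u \in \mc{H}^k.
\end{equation}
Let $\sigma(h_1 \ldots h_l) = (-1)^l q^{l(l-1)/2} h_l \ldots h_1$. Its norm on $\mc{H}^l$ is $\abs{q}^{l(l-1)/2}$, and
\begin{equation}
\label{Antipode}
\sum_{k+l=n} m_{k,l} (1 \otimes \sigma) m_{k,l}^\ast = 0, \qquad n > 0.
\end{equation}
Indeed, for $n \notin I$ the subsets $I$ and $I \cup \set{n}$ produce the same word, with the same power of $q$ and opposite signs.

\begin{Lemma}
\label{Lemma:Invertible}
$\norm{m_{k,l}^{-1}} \leq C$ for all $k, l$.
\end{Lemma}

\begin{proof}
Let $\delta_k = \inf_l \norm{m_{k,l}^{-1}}^{-1}$ and $\mu = 1_{\mc{H}} \otimes m_{k,l}$. Since $m_{k+1,l} (m_{1,k} \otimes 1) = m_{1,k+l} \, \mu$, each $\delta_k$ is positive. Put $Y_n = m_{1,n}^\ast m_{1,n}$, so that $c \leq Y_n \leq C$. Apply \eqref{Coproduct} to $m_{1,k+l}^\ast m_{k+1,l}$, and in the term $i=1$ substitute
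\[
m_{k+1,l-1} = m_{k,l} (1 \otimes m_{1,l-1}) (m_{k,1}^{-1} \otimes 1).
\]
The result is $\norm{\mu^{-1} Y_{k+l} \mu - Y_k \otimes 1} \leq C \theta^k$. For large $k$, the holomorphic functional calculus gives $\norm{\mu^{-1} Y_{k+l}^{1/2} \mu - Y_k^{1/2} \otimes 1} \leq C \theta^k$. Therefore
\[
\norm{m_{k+1,l} (m_{1,k} \otimes 1) v} = \norm{Y_{k+l}^{1/2} \mu v} \geq \delta_k (1 - C \theta^k) \norm{(m_{1,k} \otimes 1) v}.
\]
So $\delta_{k+1} \geq (1 - C \theta^k) \delta_k$ for large $k$, and $\inf_k \delta_k > 0$.
\end{proof}

Thus $g_k = \sum_{v \in B_k} \ell(v) \ell(v)^\ast$ satisfies $c \leq g_k \leq C$ on $\mc{F}_{\geq k}$. The operator matrix $[\ell(u)^\ast \ell(v)]_{u, v \in B_k}$ obeys the same bounds.

\subsection{A partition of unity}
For $q=0$, the vectors $e_j$ have the two properties in the next proposition. For $q \neq 0$ we need vectors of all degrees.

\begin{Prop}
\label{Prop:Partition}
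There is a countable family $\set{v_\alpha}$ of homogeneous vectors of positive degree such that $\sum_\alpha \ell(v_\alpha) \ell(v_\alpha)^\ast \leq 1$ and
\begin{equation}
\label{Frame}
c \norm{\zeta}^2 \leq \sum_{\vec{\alpha}} \abs{\ip{\zeta}{v_{\vec{\alpha}}}}^2 \leq \norm{\zeta}^2, \qquad \zeta \in \mc{F}.
\end{equation}
Here $\vec{\alpha}$ runs over all finite sequences of indices, $v_{\vec{\alpha}} = v_{\alpha(1)} \ldots v_{\alpha(n)}$, and $v_\emptyset = \Omega$.
\end{Prop}

\begin{proof}
Let $L_k: \mc{H}^k \otimes \mc{F} \rightarrow \mc{F}$ be the concatenation, so that $g_k = L_k L_k^\ast$. For an operator $Y$ on $\mc{H}^k$, put $[Y] = L_k (Y \otimes 1) L_k^\ast$. This operator preserves the degree. Isolating the term $i=0$ in \eqref{Coproduct}, we get
\begin{equation}
\label{Local}
\norm{[Y] L_n - L_n ([Y]|_{\mc{H}^n} \otimes 1)} \leq C \theta^{n-k} \norm{Y}, \qquad n \geq k.
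\end{equation}
Choose $\eps, \delta \in (0,1)$ such that $2 \delta \leq \eps g_k \leq 1/2$ on $\mc{F}_{\geq k}$ for all $k$. Let $k_1 = 1$ and $k_j = k_{j-1} + d j$, where $d$ is a large integer. Define
\[
T_0 = 1, \qquad Y_j = \eps T_{j-1}|_{\mc{H}^{k_j}}, \qquad T_j = T_{j-1} - [Y_j].
\]
In degrees below $k_j$ we have $T_j = T_{j-1}$. We claim that
\begin{equation}
\label{Decrease}
\tfrac{1}{4} T_{j-1} \leq T_j \leq (1 - \delta) T_{j-1} \quad \text{on } \mc{F}_{\geq k_j}.
\end{equation}
This is clear for $j=1$. Assume it for the indices below $j$, and write $T = T_{j-1}$, $n = k_j$, and $T' = T|_{\mc{H}^n} \otimes 1$. Then $4^{-j} \leq T \leq 1$, and $\norm{T L_n - L_n T'} \leq C \theta^{dj}$ by \eqref{Local}. The operator $X = T^{1/2} L_n - L_n T'^{1/2}$ solves $T^{1/2} X + X T'^{1/2} = T L_n - L_n T'$, so $\norm{X} \leq C 2^j \theta^{dj}$. Hence
\[
\pm \bigl( [Y_j] - \eps T^{1/2} g_n T^{1/2} \bigr) \leq C 2^j \theta^{dj} \leq C 8^j \theta^{dj} \, T.
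\]
For $d$ large this is at most $\delta T$ for all $j$, and \eqref{Decrease} follows.

So $T_j$ decreases to a positive operator $T_\infty \geq P_0$. Since $k_j = O(j^2)$, the numbers $t_n = \norm{T_\infty P_n}$ are summable. Let $\set{v_\alpha}$ consist of the vectors $Y_j^{1/2} v$, for $j \geq 1$ and $v \in B_{k_j}$, and put $\Theta(X) = \sum_\alpha \ell(v_\alpha) X \ell(v_\alpha)^\ast$. Then $\Theta(1) = 1 - T_\infty$. Since $\Theta^n(1)$ is supported on $\mc{F}_{\geq n}$, we have $\sum_{k \geq 0} \Theta^k(T_\infty) = 1$. In particular,
\[
F := \sum_{\vec{\alpha}} \ro{v_{\vec{\alpha}}} = \sum_{k \geq 0} \Theta^k(P_0) \leq 1.
\]

For the lower bound, we estimate $\sum_k \Theta^k(P_n)$ in two ways. It equals $\sum_{v \in B_n} r(v) F r(v)^\ast$, so it is at most $C$. It is also at most $C_n F$, because the family contains the vectors $\sqrt{\eps} e_j$ and so $P_n \leq C_n \Theta^n(P_0)$. Thus for every $N$,
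\[
1 \leq \Bigl( \sum_{n \leq N} t_n C_n \Bigr) F + C \sum_{n > N} t_n.
\]
Taking $N$ large gives $F \geq c$.
\end{proof}

\subsection{The Wick map}
The $q$-Gaussian algebra $\mc{M} = \Gamma_q(\mc{H}_0)$ is the von Neumann algebra generated by the operators $\ell(h) + \ell(h)^\ast$, $h \in \mc{H}_0$. For $\mc{H}_0 = L^2(\mf{R}_+)$ and $h = \chf{[0,t)}$, these operators form the $q$-Brownian motion. The vacuum state $\tau$ is a faithful trace, $\mc{F} = L^2(\mc{M}, \tau)$, and $J$ is the modular conjugation \cite{BKS}. We identify $x \in \mc{M}$ with $x \Omega$.

\begin{Notation}
Let $\mc{T}_0$ be the unital $\ast$-algebra generated by the $\ell(e_j)$, and $\mc{T}$ its norm closure. It acts on $\mc{F}$ on the right by $\zeta \cdot T = J T^\ast J \zeta$. For elements of $\mc{M}$ this formula gives the usual right multiplication. A \emph{column} is a countable family $(S_\alpha)$ in $\mc{T}_0$ for which the partial sums of $\sum S_\alpha^\ast S_\alpha$ are bounded.
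\end{Notation}

For $\zeta \in \Falg$, let $W(\zeta)$ be the element of $\mc{M}$ with $W(\zeta) \Omega = \zeta$. The Wick formula \cite[Proposition 2.7]{BKS} can be written as the finite sum
\begin{equation}
\label{Wick}
W(\zeta) = \sum_{l \geq 0} \sum_{v \in B_l} \ell(\zeta \cdot \ell(v)) \, \ell(v)^\ast.
\end{equation}
Part (a) below is a form of the inverse Wick formula; compare \cite{EP}.

\begin{Lemma}
\label{Lemma:Wick}
Let $S, T \in \mc{T}_0$.
\begin{enumerate}
\item[(a)]
There are columns such that $\ell(\zeta) = \sum_\alpha W(\zeta \cdot R_\alpha^\ast) S_\alpha$ for all $\zeta \in \Falg$.
\item[(b)]
There are columns, depending on $S$, such that for all $\zeta \in \Falg$,
\[
W(\zeta) S = W(\zeta \cdot S) + \sum_\alpha \ell(\zeta \cdot R_\alpha^\ast) S_\alpha.
\]
\item[(c)]
For $\zeta \in \Falg \cap \mc{F}_{\geq k}$,
\[
\norm{T \ell(\zeta) - \ell(T \zeta)} + \norm{T (\zeta \cdot S) - (T \zeta) \cdot S} \leq C_{S,T} \, \theta^k \norm{\zeta}.
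\]
\end{enumerate}
For each $\zeta$, the sums in \textup{(a)} and \textup{(b)} are finite.
\end{Lemma}

\begin{proof}
By \eqref{Wick}, \eqref{Antipode} and the associativity of $m$,
\[
\ell(\zeta) = \sum_{l \geq 0} \sum_{v \in B_l} W(\zeta \cdot \ell(v)) \, \ell(\sigma v)^\ast.
\]
On $\mc{H}^l$, $\sigma$ is $\abs{q}^{l(l-1)/2}$ times a unitary. Dividing this scalar evenly between the two factors, we get columns, since $g_l \leq C$. This proves (a).

For $h = e_j$, equation \eqref{Wick} and the adjoint of \eqref{Commutation} give
\[
W(\zeta) \ell(h) = W(\zeta \cdot \ell(h)) + \sum_{l \geq 0} q^l \sum_{v \in B_l} \ell(\zeta \cdot \ell(v)) \, \ell(h) \ell(v)^\ast.
\]
So (b) holds for $S = \ell(h)$. It holds with an empty sum for $S = \ell(h) + \ell(h)^\ast$. The operators for which it holds form an algebra, which is therefore $\mc{T}_0$.

It suffices to check (c) for homogeneous $\zeta$ and for generators. In that case it follows from \eqref{Commutation}, and from the relations $[\ell(h), r(h')] = 0$ and $[\ell(h)^\ast, r(h')] P_k = q^k \ip{h'}{h} P_k$.
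\end{proof}

\begin{Defn}
Let $\mc{T}$ be represented on a Hilbert space $K$. A vector $\xi \in K$ is \emph{bounded} if $\norm{W(\zeta) \xi} \leq \beta \norm{\zeta}$ for some $\beta$ and all $\zeta \in \Falg$. The least such constant is $\beta(\xi)$, and $W(\zeta) \xi$ is then defined for all $\zeta \in \mc{F}$ by continuity. For any $\xi$, denote by $D_\xi: K \rightarrow \mc{F}$ the bounded conjugate-linear operator, if there is one, with
\[
\ip{\ell(\zeta) \kappa}{\xi} = \ip{\zeta}{D_\xi \kappa}, \qquad \zeta \in \Falg,\ \kappa \in K.
\]
Note that $D_\xi \ell(v) = r(v)^\ast D_\xi$.
\end{Defn}

\begin{Lemma}
\label{Lemma:D}
Let $\xi$ be bounded and $T \in \mc{T}_0$. Then $D_{T \xi}$ exists and $\norm{D_{T \xi}} \leq C_T \beta(\xi)$. The functional $x \mapsto \ip{x T \xi}{T \xi}$ on $W(\Falg)$ extends to a normal functional on $\mc{M}$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Lemma:Wick}(a),
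\[
\abs{\ip{\ell(\zeta) \kappa}{\xi}} \leq \beta(\xi) \sum_\alpha \norm{S_\alpha \kappa} \norm{\zeta \cdot R_\alpha^\ast} \leq C \beta(\xi) \norm{\kappa} \norm{\zeta}.
\]
Part (c), applied to $T^\ast$, gives the bound for $T \xi$. Now part (b) shows that $\ip{W(\zeta) T \xi}{T \xi}$ is bounded by a multiple of $\norm{\zeta}$. So the functional has a density in $L^2(\mc{M})$.
\end{proof}

\subsection{Normal representations}
In a representation of $\mc{T}$, consider the largest subspace on which the action of $W(\Falg)$ extends normally to $\mc{M}$. Bounded vectors are dense in it, so by Lemma~\ref{Lemma:D} it is invariant under $\mc{T}$. For the universal representation, it therefore corresponds to a central projection of $\mc{T}^{\ast \ast}$.

\begin{Notation}
Let $\mc{B}$ be the corresponding direct summand of $\mc{T}^{\ast \ast}$. It contains $\mc{M}$ as a von Neumann subalgebra. Its normal positive functionals are the positive functionals on $\mc{T}$ whose restrictions to $W(\Falg)$ are normal. Let $L^2(\mc{B})$ be its standard form, and $\phi^{1/2}$ the vector in the positive cone representing $\phi$. The Fock representation is irreducible, because $\Omega$ is cyclic and spans the kernel of $g_1$. So $B(\mc{F})$ is a direct summand of $\mc{B}$. Denote its unit by $z_0$.
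\end{Notation}

We show in the appendix that $\mc{B}$ is injective.

\begin{Lemma}
\label{Lemma:Onto}
In $\mc{B}$, $\sum_{v \in B_k} \ell(v) \ell(v)^\ast \geq c (1 - z_0)$ for all $k$.
\end{Lemma}

\begin{proof}
Let $K = (1 - z_0) L^2(\mc{B})$. By Lemma~\ref{Lemma:Invertible}, the row $(\ell(v))_{v \in B_k}$ is bounded below on $\mc{H}^k \otimes K$, uniformly in $k$. So it suffices to show that it has dense range, and by iteration we may assume $k=1$. A vector orthogonal to the range is killed by all $\ell(e_j)^\ast$. Its functional is then a multiple of the vacuum state, so it lies in the range of $z_0$ and is zero.
\end{proof}

Fix a free ultrafilter on $\mf{N}$. Limits of bounded sequences which need not converge are taken along it. Let $\mc{F}^\omega$ be the ultrapower of the Hilbert space $\mc{F}$.

\begin{Defn}
A norm-bounded sequence $x = (x_n)$ in $\mc{M}$ is \emph{deep} if $\norm{P_k x_n}_2 \rightarrow 0$ as $n \rightarrow \infty$ for every $k$. Let $\mc{E} \subset \mc{F}^\omega$ be the closed span of the vectors $T x \cdot S$, for $x$ deep and $S, T \in \mc{T}$.
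\end{Defn}

On $\mc{E}$, the two actions of $\mc{T}$ commute by Lemma~\ref{Lemma:Wick}(c), and they are normal by Lemma~\ref{Lemma:D}. So $\mc{E}$ is a $\mc{B}$-bimodule. For $a, b \in \mc{M}$ and $x$ deep, approximation in $L^2(\mc{M})$ shows that $a x \cdot b = (a x_n b)$. For $\zeta \in \mc{E}$, write
\[
\omega_\zeta(T) = \ip{\zeta \cdot T}{\zeta}, \qquad T \in \mc{B}.
\]

The following is an analog of the Cotlar identity of Mei and Ricard \cite{MR}.

\begin{Prop}
\label{Prop:Cotlar}
Let $x$ be deep, and let $\xi, \xi_n \in L^2(\mc{B})$ be bounded vectors with $\sup_n \beta(\xi_n) < \infty$. For $S \in \mc{B}$ and $T \in \mc{T}_0$,
\begin{equation}
\label{Cotlar}
\begin{split}
\lim_n \ip{x_n S \xi}{T^\ast \xi_n} = \lim_n \Bigl[ & \ip{S \xi}{W(J (T x)_n) \xi_n} + \ip{W((x \cdot S)_n) \xi}{T^\ast \xi_n} \\
& - \ip{W((T x \cdot S)_n) \xi}{\xi_n} \Bigr].
\end{split}
\end{equation}
If $\xi_n = \xi' y_n$ for a fixed bounded $\xi'$ and unitaries $y_n \in \mc{M}$, this holds for all $T \in \mc{B}$.
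\end{Prop}

\begin{proof}
First let $S, T \in \mc{T}_0$, and replace $x_n$ by $W(\zeta)$ with $\zeta \in \Falg$. Apply Lemma~\ref{Lemma:Wick}(b) to $\zeta$ and to $T \zeta$. The difference between the two sides becomes
\[
\sum_\alpha \ip{\bigl[ T \ell(\zeta \cdot R_\alpha^\ast) - \ell((T \zeta) \cdot R_\alpha^\ast) \bigr] S_\alpha \xi}{\xi_n}.
\]
By Lemma~\ref{Lemma:D}, the terms outside a finite set $I$ contribute at most
\[
C_{S,T} \, \beta(\xi_n) \norm{\zeta} \Bigl( \sum_{\alpha \notin I} \norm{S_\alpha \xi}^2 \Bigr)^{1/2}.
\]
By Lemma~\ref{Lemma:Wick}(c), each single term is $O(\theta^k \norm{\zeta})$ for $\zeta \in \mc{F}_{\geq k}$. So the difference is a linear functional of $\zeta$ which is bounded uniformly in $n$, and whose norm on $\mc{F}_{\geq k}$ tends to zero uniformly in $n$. By Kaplansky's theorem, the same functional gives the difference for $\zeta = x_n$. Since $x$ is deep, \eqref{Cotlar} follows. In the stated generality, both sides are continuous in $S$ and $T$ for the strong-$\ast$ topology on bounded sets.
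\end{proof}

\section{A uniform bound for Green operators}
This section does not involve the $q$-Fock space, and its notation is independent of the rest of the paper. Let $(\mc{P}, \tau)$ be a tracial von Neumann algebra and $K$ a right Hilbert $\mc{P}$-module. Let $(a_i)_{i \in I}$ be a countable family of operators on $K$ commuting with $\mc{P}$, such that $\sum a_i^\ast a_i \leq 1$. Put $\mc{L}(Y) = \sum a_i Y a_i^\ast$. The \emph{Green operator} of a positive trace class operator $\rho$ on $K$ is $G = \sum_{n \geq 0} \mc{L}^n(\rho)$. Neither $\rho$ nor $G$ is assumed to commute with $\mc{P}$.

\begin{Thm}
\label{Thm:Green}
Suppose that $G$ is bounded, and let $\eta \in K$ satisfy $\ro{\eta} \leq \rho$. Then there is a positive operator $\nu$ on $\ell^2(I)$ with $\Tr \nu \leq \norm{G} \norm{\eta}^2$ and the following property. For every finitely supported $\mb{c} = (c_i)$, and every sequence of unitaries $y_n \in \mc{P}$ converging weakly to zero,
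\[
\limsup_{n \rightarrow \infty} \Bigl\Vert G^{1/2} \Bigl( \sum_i c_i a_i^\ast \eta y_n \Bigr) \Bigr\Vert^2 \leq \ip{\nu \mb{c}}{\mb{c}}.
\]
\end{Thm}

For a single unitary, such a bound follows at once from $\mc{L}(G) \leq G$. The point is that one operator $\nu$ serves for all the sequences.

\subsection{A dilation}
By scaling, we may assume that $\norm{G} = 1$. We may also assume that $\sum a_i^\ast a_i = 1$. Indeed, let $\Delta = (1 - \sum a_i^\ast a_i)^{1/2}$, replace $K$ by $K \oplus K \oplus \ldots$, extend the $a_i$ and $\rho$ by zero, and add the operator
\[
(\kappa_0, \kappa_1, \ldots) \mapsto (0, \Delta \kappa_0, \kappa_1, \ldots)
\]
to the family. The new Green operator is $G \oplus \Delta G \Delta \oplus \Delta G \Delta \oplus \ldots$.

Fix $r, \lambda \in (0,1)$. Below, $o(1)$ denotes a quantity which tends to zero with $\lambda$, uniformly in $r$ and in the unitaries of $\mc{P}$.

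The operator $Z = \sum r^n \mc{L}^n(\rho)$ is at most $1$ and has trace $\Tr \rho / (1-r)$. Since $r \mc{L}(Z) = Z - \rho$, the closure $K_0$ of its range is invariant under the $a_i$. Regard $Z$ as an injective operator on $K_0$, and let $d_i = \sqrt{r} \, a_i|_{K_0}$. Put
\[
d_i(z) = Z^{-z} d_i Z^z, \qquad 0 \leq \Rea z \leq 1/2.
\]
For real $t$,
\begin{equation}
\label{Row-column}
\sum_i d_i(\mathrm{i} t)^\ast d_i(\mathrm{i} t) = r, \qquad \sum_i d_i(\tfrac{1}{2} + \mathrm{i} t) \, d_i(\tfrac{1}{2} + \mathrm{i} t)^\ast \leq 1.
\end{equation}
Apply the three lines theorem to the matrix coefficients between finite combinations of eigenvectors of $Z$. It shows that $d_i(z)$ is a contraction, weakly continuous on the strip and analytic inside it.

Let $\gamma$ be the centered Gaussian measure of variance $\lambda^2$, and $E = \ell^2(I) \otimes L^2(\gamma)$. Define $V: K_0 \rightarrow E \otimes K_0$ by $(V v)(i,t) = d_i(\mathrm{i} t) v$. Averages over the modular group of this kind appear in the recovery maps of \cite{JRSWW}. Let
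\[
\hat{K} = \bigoplus_{n \geq 0} E^{\otimes n} \otimes K = K \oplus (E \otimes \hat{K}),
\]
with $\mc{P}$ acting on the factor $K$. Let $\hat{V}: \hat{K} \rightarrow E \otimes \hat{K}$ be the projection onto the second summand; it commutes with $\mc{P}$. Since $V^\ast V = r$, the recursion
\[
f v = \sqrt{1-r} \, v \oplus (1 \otimes f) V v
\]
defines an isometry $f: K_0 \rightarrow \hat{K}$, and $\hat{V} f = (1 \otimes f) V$. Note that $\eta = Z^{1/2} \eta_0$ with $\norm{\eta_0} \leq 1$. Put $\kappa = f \eta$.

\subsection{Comparison of translates}
The map $f$ is a product of many small rotations. Nevertheless, it nearly respects the action of $\mc{P}$ on $\eta$.

\begin{Lemma}
\label{Lemma:Overlap}
For unitary $y \in \mc{P}$, $\norm{Z^{1/4} \bigl( f^\ast (\kappa y) - \eta y \bigr)} = o(1)$.
\end{Lemma}

\begin{proof}
Denote by a prime the conjugate of an object by the unitary $v \mapsto v y$. Since this unitary commutes with the $a_i$, we have $d_i' = \sqrt{r} \, a_i|_{K_0'}$. Also $\kappa y = f'(\eta y)$. Let $B = f'^\ast f$, and let $B_0: K_0 \rightarrow K_0'$ be the orthogonal projection. We have to show that $\norm{Z^{1/4} (B - B_0)^\ast (\eta y)} = o(1)$. By the definitions,
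\begin{equation}
\label{Recursions}
\begin{split}
B &= (1-r) B_0 + \int \sum_i d_i'(\mathrm{i} t)^\ast B \, d_i(\mathrm{i} t) \,d\gamma(t), \\
B_0 &= (1-r) B_0 + \sum_i d_i'^\ast B_0 d_i.
\end{split}
\end{equation}

On the Hilbert--Schmidt operators from $K_0$ to $K_0'$, consider
\[
S(z) X = \sum_i d_i'(\tfrac{1}{2} - \bar{z})^\ast X d_i(z).
\]
By \eqref{Row-column} and the Cauchy--Schwarz inequality, the partial sums are contractions on both boundary lines of the strip, even if their terms are multiplied by arbitrary phases. So the sum converges weakly on the strip to an analytic family of contractions. Write $S_t = S(\frac{1}{4} + \mathrm{i} t)$. For bounded $X$,
\[
S_t (Z'^{1/4} X Z^{1/4}) = Z'^{1/4} \Bigl( \sum_i d_i'(\mathrm{i} t)^\ast X d_i(\mathrm{i} t) \Bigr) Z^{1/4}.
\]
The operator $Z'' = Z' - \rho'/2$ is injective and dominates $\sum d_i' Z' d_i'^\ast$. So the same argument applies with $Z''^{-z} d_i' Z'^z$ in place of $d_i'(z)$. It gives a case of the monotonicity theorem of Lieb and Petz \cite{Pet}:
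\begin{equation}
\label{Monotone}
\norm{S_0 (Z'^{1/4} X Z^{1/4})}_2 \leq \norm{Z''^{1/4} X Z^{1/4}}_2.
\end{equation}

Define a seminorm by $\en{u}^2 = 2 \Rea \ip{(1 - S_0) u}{u}$. Its square dominates both $\norm{u}_2^2 - \norm{S_0 u}_2^2$ and $\norm{u}_2^2 - \norm{S_0^\ast u}_2^2$. We need the Schwarz lemma in the form
\begin{equation}
\label{Schwarz}
\abs{\ip{(S_t - S_0) u}{v}} \leq \tfrac{1}{2} \bigl( e^{2 \pi \abs{t}} - 1 \bigr) \en{u} \, \en{v}.
\end{equation}
To prove it, note that $w = \tanh \pi t$ maps $\abs{\operatorname{Im} t} < 1/4$ onto the unit disk. Expand $S_t = S_0 + \sum_{n \geq 1} A_n w^n$. The matrix
$\bigl( \begin{smallmatrix} S_0 & 0 \\ A_n & S_0 \end{smallmatrix} \bigr)$
is a compression of a contractive multiplication operator on the Hardy space. Apply it to $(u, s S_0^\ast v)$ and pair the result with $(S_0 u, s v)$, for $s > 0$. This gives $2 s \Rea \ip{A_n u}{v} \leq \en{u}^2 + s^2 \en{v}^2$. So $\abs{\ip{A_n u}{v}} \leq \en{u} \, \en{v}$, and summing over $n$ gives \eqref{Schwarz}.

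Let $\bar{S} = \int S_t \,d\gamma(t)$, and let $\delta = o(1)$ be the integral of the coefficient in \eqref{Schwarz}. Put $u = Z'^{1/4} B Z^{1/4}$ and $u_0 = Z'^{1/4} B_0 Z^{1/4}$. By \eqref{Recursions},
\[
(1 - \bar{S}) u = (1-r) u_0 = (1 - S_0) u_0.
\]
Thus $\en{u_0}^2 \leq 2 (1-r) \Tr Z = 2 \Tr \rho$. Also $(1 - S_0)(u - u_0) = (\bar{S} - S_0) u$, so that $\en{u - u_0} \leq 2 \delta \en{u}$. We conclude that $\en{u - u_0} = o(1)$.

Finally, let $Y = (B - B_0) Z^{1/4}$ and $H = Z'^{1/2} - Z''^{1/2}$, so that $\norm{Y} \leq 2$ and $0 \leq H \leq 1$. By \eqref{Monotone}, $\norm{H^{1/2} Y}_2 \leq \en{u - u_0}$. Since $\rho'/2 = Z'^{1/2} H + H Z''^{1/2}$, for any unit vector $v$
\[
\abs{\ip{Y v}{\eta y}}^2 \leq \ip{\rho' Y v}{Y v} \leq 4 \norm{Y v} \norm{H Y v} \leq 8 \en{u - u_0}. \qedhere
\]
\end{proof}

\begin{Cor}
\label{Cor:Bounded}
There is $\kappa_0 \in \hat{K}$ such that $\norm{\kappa_0} \leq \norm{\eta}$, $\norm{\kappa - \kappa_0} = o(1)$, and $\norm{\kappa_0 x} \leq \lambda^{-1/2} \norm{x}_2$ for all $x \in \mc{P}$.
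\end{Cor}

\begin{proof}
Pairing the vector in the lemma with $Z^{1/4} \eta_0$, we get $\ip{\kappa y}{\kappa} = \ip{\eta y}{\eta} + o(1)$ for all unitaries $y$, and so for all projections. Write $\ip{\kappa y}{\kappa} = \tau(h y)$ and let $p = \chf{(1/\lambda, \infty)}(h)$. Then $\tau(p) \leq \lambda$, so $\norm{\kappa p}^2 = \norm{\eta p}^2 + o(1) = o(1)$. Take $\kappa_0 = \kappa (1-p)$.
\end{proof}

\subsection{An approximate intertwiner}
The next lemma is the substitute for the count of leaves and branch points. Let $\mc{P}$ act on $K_0 \otimes L^2(\mc{P})$ through the second factor.

\begin{Lemma}
\label{Lemma:Count}
There is a contraction $U: \hat{K} \rightarrow K_0 \otimes L^2(\mc{P})$, commuting with $\mc{P}$, with the following property. For $e \in E$, let $b = (e^\ast \otimes 1) V$, $\hat{b} = (e^\ast \otimes 1) \hat{V}$, and
\[
v = \hat{b}^\ast \kappa_0 - U^\ast (b^\ast \otimes 1) U \kappa_0.
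\]
If the Gram matrix of $y_1, \ldots, y_N \in \mc{P}$ has norm at most $2$, then for $0 < \eps < 1$
\[
\frac{1}{N} \sum_{n=1}^N \norm{\chf{[\eps,1]}(Z) f^\ast (v y_n)} \leq \frac{4 \norm{e}}{\eps N^{1/4}} \Bigl( \frac{\Tr \rho}{\lambda} \Bigr)^{1/2}.
\]
\end{Lemma}

\begin{proof}
For a vector $u$ in a $\mc{P}$-module, let $L_u$ be the closure of $x \mapsto u x$ on $L^2(\mc{P})$. The commutant of $\mc{P}$ on $\hat{K} \oplus (K_0 \otimes L^2(\mc{P}))$ has a semifinite trace with $\Tr_{\mc{P}}(L_u L_{u'}^\ast) = \ip{u}{u'}$. Diagonalize $Z = \sum \mu_k \ro{u_k}$, and let
\[
Y = \sum_k \mu_k L_{f u_k} L_{u_k \otimes 1}^\ast, \qquad \text{so that} \qquad Y(u \otimes x) = (f Z u) x.
\]
The series converges in both $L^1(\Tr_{\mc{P}})$ and $L^2(\Tr_{\mc{P}})$. Write the polar decomposition as $Y = g U^\ast$, where $g = \abs{Y^\ast}$. Let $\iota u = u \otimes 1$. For any bounded $\mc{P}$-linear $U': \hat{K} \rightarrow K_0 \otimes L^2(\mc{P})$,
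\[
\Tr_{\mc{P}}(U' Y) = \Tr(\iota^\ast U' f Z).
\]
For $U' = U$, this number is $\Tr_{\mc{P}} g$. Now take $U' = (V^\ast \otimes 1)(1 \otimes U) \hat{V}$. Then $\iota^\ast U' f = V^\ast (1 \otimes \iota^\ast U f) V$, while
\[
\int \sum_i d_i(\mathrm{i} t) Z d_i(\mathrm{i} t)^\ast \,d\gamma(t) = Z - \int Z^{-\mathrm{i} t} \rho Z^{\mathrm{i} t} \,d\gamma(t).
\]
It follows that $\Rea \Tr_{\mc{P}}(U' Y) \geq \Tr_{\mc{P}} g - \Tr \rho$. Expanding the square,
\[
\norm{\bigl( \hat{V} - (1 \otimes U^\ast)(V \otimes 1) U \bigr) g^{1/2}}_{L^2(\Tr_{\mc{P}})}^2 \leq 2 \Tr_{\mc{P}} g - 2 \Rea \Tr_{\mc{P}}(U' Y) \leq 2 \Tr \rho.
\]
Since $\norm{L_{\kappa_0}} \leq \lambda^{-1/2}$, we obtain
\[
\norm{g^{1/2} v} \leq M := \norm{e} (2 \Tr \rho / \lambda)^{1/2}.
\]

Write $v = v' + v''$ with $v' = \chf{[0, \sqrt{N}]}(g) v$. Then $\norm{v''} \leq M N^{-1/4}$ and $\norm{Y^\ast v'} = \norm{g v'} \leq M N^{1/4}$. Since $\ip{u}{Z f^\ast(v' y_n)} = \ip{u \otimes y_n^\ast}{Y^\ast v'}$ for $u \in K_0$, the bound on the Gram matrix gives
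\[
\sum_{n=1}^N \norm{Z f^\ast (v' y_n)}^2 \leq 2 M^2 N^{1/2}.
\]
So the average in the statement is at most $(1 + \sqrt{2}/\eps) M N^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Green}]
Let $\mb{c}$ be a finitely supported unit vector. Put $a = \sum \bar{c}_i a_i$, $d(z) = \sum \bar{c}_i d_i(z)$, and
\[
b_s = \int d(\tfrac{1}{2} + \mathrm{i}(s+t)) \,d\gamma(t) = Z^{-\mathrm{i} s} b_0 Z^{\mathrm{i} s}, \qquad s \in \mf{R}.
\]
These are contractions. The Gaussian density is entire, so we may move the contour to the line $\Rea z = 0$:
\[
b_s = \int d(\mathrm{i} t) \exp \Bigl( \frac{t^2 - (t - s + \mathrm{i}/2)^2}{2 \lambda^2} \Bigr) \,d\gamma(t) = (e_s^\ast \otimes 1) V.
\]
Here $e_s \in E$ does not depend on $r$, and is bounded for $s$ in a bounded set. Let $\hat{b}_s$ and $v_s$ correspond to $e_s$ as in Lemma~\ref{Lemma:Count}. Since $\hat{b}_s f = f b_s$ and $\hat{b}_s$ commutes with $\mc{P}$, for a unitary $y$
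\begin{equation}
\label{Transfer}
\norm{b_s^\ast f^\ast(\kappa_0 y) - f^\ast(v_s y)} \leq \norm{(b_s^\ast \otimes 1) U \kappa_0}.
\end{equation}

Let $\pi$ be the Cauchy distribution with Fourier transform $e^{-\abs{t}/2}$. The formula
\[
\ip{\nu_{\lambda, r} \mb{c}}{\mb{c}} = \int \norm{(b_s^\ast \otimes 1) U \kappa_0}^2 \,d\pi(s)
\]
defines a positive operator on $\ell^2(I)$. By the second inequality in \eqref{Row-column}, its trace is at most $\norm{\eta}^2$. Since $Z \leq 1$, we have $Z^{1/2} = \int Z^{\mathrm{i} s} \,d\pi(s)$, and so
\begin{equation}
\label{Cauchy}
b_0^\ast Z^{1/2} = \int Z^{\mathrm{i} s} b_s^\ast \,d\pi(s).
\end{equation}
On the other hand, $d(\frac{1}{2})^\ast Z^{1/2} = \sqrt{r} Z^{1/2} a^\ast$ and $\norm{Z^{1/2 + \mathrm{i} t} - Z^{1/2}} \leq \abs{t}$. Therefore $\norm{b_0^\ast Z^{1/2} - \sqrt{r} Z^{1/2} a^\ast} = o(1)$. Let $\chi = \chf{[\lambda, 1]}(Z)$. By Lemma~\ref{Lemma:Overlap} and Corollary~\ref{Cor:Bounded},
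\[
\sqrt{r} \norm{Z^{1/2} a^\ast (\eta y)} = \norm{\chi b_0^\ast Z^{1/2} f^\ast(\kappa_0 y)} + o(1).
\]
By \eqref{Cauchy} and \eqref{Transfer}, this is at most
\[
\ip{\nu_{\lambda,r} \mb{c}}{\mb{c}}^{1/2} + \int_{\abs{s} \leq 1/\lambda} \norm{\chi f^\ast(v_s y)} \,d\pi(s) + o(1).
\]

Let $\nu_\lambda$ be a weak operator limit of $\nu_{\lambda, r}$ along a sequence $r \rightarrow 1$, and $\nu$ a weak operator limit of $\nu_\lambda$ along a sequence $\lambda \rightarrow 0$. These choices do not involve $\mb{c}$ or any unitaries, and $\Tr \nu \leq \norm{\eta}^2$. Given $(y_n)$, pass to a subsequence along which the upper limit in the theorem is a limit, and whose Gram matrix has norm at most $2$. Average the last estimate over $y_1, \ldots, y_N$, use Lemma~\ref{Lemma:Count}, and let $r \rightarrow 1$, so that $Z$ increases to $G$. We get
\[
\frac{1}{N} \sum_{n=1}^N \norm{G^{1/2} a^\ast (\eta y_n)} \leq \ip{\nu_\lambda \mb{c}}{\mb{c}}^{1/2} + C_{\lambda, \rho} N^{-1/4} + o(1).
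\]
Now let $N \rightarrow \infty$, and then $\lambda \rightarrow 0$.
\end{proof}

\section{Amenable subalgebras of the $q$-Gaussian algebra}

\subsection{Central states}
We return to the inclusion $\mc{M} \subset \mc{B}$.

\begin{Defn}
Let $\mc{P} \subset \mc{M}$ be a von Neumann subalgebra. A normal positive functional $\phi$ on $\mc{B}$ is \emph{$\mc{P}$-central} if $\phi(x T) = \phi(T x)$ for all $x \in \mc{P}$, $T \in \mc{B}$. Equivalently, $x \phi^{1/2} = \phi^{1/2} x$ for $x \in \mc{P}$. Denote by $e(\mc{P})$ the supremum of the supports of such functionals, and by $\mc{S}(\mc{P})$ the set of those which restrict to $\tau$ on $\mc{M}$.
\end{Defn}

The projection $e(\mc{P})$ plays the role of the set of ends of $\mc{P}$. It commutes with $\mc{P}$ and with $\mc{P}' \cap \mc{M}$.

\begin{Lemma}
\label{Lemma:Amenable}
$\mc{P}$ is amenable if and only if $\mc{S}(\mc{P})$ is non-empty.
\end{Lemma}

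\begin{proof}
If $\mc{P}$ is amenable, there is a conditional expectation from $B(\mc{F})$ onto $(J \mc{P} J)'$. Its composition $\phi$ with the vacuum state is centralized by $\mc{P}$ and equals $\tau$ on $\mc{M}$. The restriction of $\phi$ to $\mc{T}$ is a normal state on $\mc{B}$. Both states have the same values on $x T$ and $T x$, for $x \in \mc{M}$ and $T \in \mc{T}$, because these values are continuous in $\norm{x}_2$. So this normal state is in $\mc{S}(\mc{P})$.

Conversely, let $e$ be the support of $\phi \in \mc{S}(\mc{P})$. Then $\mc{P} \cong \mc{P} e$ lies in the centralizer of a faithful normal state on $e \mc{B} e$, and so is the range of a conditional expectation. By Proposition~\ref{Prop:Nuclear}, $e \mc{B} e$ is injective.
\end{proof}

From now on, $\mc{A} \subset \mc{M}$ is a fixed diffuse abelian subalgebra. Bo\.{z}ejko's inequality \cite{Boz} says that $\norm{W(\zeta)} \leq C (k+1) \norm{\zeta}$ on $\mc{H}^k$, or dually that $\norm{P_k x}_2 \leq C (k+1) \norm{x}_1$. Partition $1$ into $n$ projections in $\mc{A}$ of trace $1/n$, and add them with random signs. The sum $w_n$ satisfies $\mf{E} \norm{P_k w_n}_2^2 \leq C (k+1)^2 / n$. So we can fix a deep sequence $w = (w_n)$ of self-adjoint unitaries in $\mc{A}$. Let
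\[
\psi(T) = \omega_w(T) = \ip{T w}{w}.
\]
Since $w$ commutes with $\mc{A}$, we have $\psi \in \mc{S}(\mc{A})$. Also $\psi(z_0) = 0$, since no non-zero trace class operator commutes with $\mc{A}$.

\begin{Lemma}
\label{Lemma:Abelian}
For $\phi \in \mc{S}(\mc{A})$ and any projection $p \in \mc{A}' \cap \mc{B}$, $\phi(p) \leq 3 \psi(p)^{1/2}$. Moreover, $e(\mc{A})$ is the support of $\psi$.
\end{Lemma}

\begin{proof}
Let $\phi$ be any $\mc{A}$-central functional with $\phi|_{\mc{M}} \leq \tau$. In \eqref{Cotlar}, take $x = w$, $\xi = \phi^{1/2}$, $\xi_n = \xi w_n$, and $S = T = p$. The left-hand side is $\phi(p)$, and each term on the right is at most $\psi(p)^{1/2}$. In particular, the support of $\phi$ is under that of $\psi$. A general $\mc{A}$-central functional is a norm limit of multiples of such $\phi$, namely of its compressions by the spectral projections of its density on $\mc{M}$.
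\end{proof}

\subsection{Ends of an amenable extension}
In this subsection, $\mc{A} \subset \mc{P} \subset \mc{M}$ with $\mc{P}$ amenable. Fix $\phi \in \mc{S}(\mc{P})$, and let $\xi = \phi^{1/2}$ and $D = D_\xi$. Let $Q$ be the projection of $\mc{F}^\omega$ onto $\mc{E} \cdot (1 - z_0)$. It commutes with the right action of $\mc{T}$.

Call a subset of $\mc{E}$ \emph{dominated} if there is a normal functional $\nu$ on $\mc{B}$ with $\omega_\zeta \leq \nu$ for all $\zeta$ in the subset. This property is preserved by finite sums, and by right multiplication by a fixed element of $\mc{B}$.

\begin{Prop}
\label{Prop:Dominated}
Let $\eta \in \mc{T}_0 \xi$. The set of vectors $Q \bigl( D(\eta y_n) \bigr)_n$, where $(y_n)$ ranges over the sequences of unitaries in $\mc{P}$ converging weakly to zero, is dominated.
\end{Prop}

\begin{proof}
On $K = L^2(\mc{B})$, let $\mc{L}(Y) = \sum \ell(v_\alpha)^\ast Y \ell(v_\alpha)$, with $v_\alpha$ from Proposition~\ref{Prop:Partition}. Let $G$ be the Green operator of $\rho = \ro{\xi} + \ro{\eta}$. By \eqref{Frame},
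\[
c \norm{D \kappa}^2 \leq \ip{G \kappa}{\kappa} \leq \norm{D \kappa}^2 + \norm{D_\eta \kappa}^2.
\]
So $G$ is bounded, by Lemma~\ref{Lemma:D}. Fix $N$ and put $\mc{L}_N = \frac{1}{N} \sum_{n=1}^N \mc{L}^n$. Then $\rho_N = G - \mc{L}_N(G)$ is of trace class and dominates $\rho$. Since $\mc{L}_N^k(G) \leq \mc{L}^k(G) \rightarrow 0$ strongly, $G$ is also the Green operator of $\rho_N$ for $\mc{L}_N$. Apply Theorem~\ref{Thm:Green} to the operators $N^{-1/2} \ell(v_{\vec{\alpha}})^\ast$, where $\vec{\alpha}$ has between $1$ and $N$ entries. For every $\zeta$ in our set, we get
\[
\Bigl\Vert r \Bigl( \sum c_{\vec{\alpha}} v_{\vec{\alpha}} \Bigr)^\ast \zeta \Bigr\Vert^2 \leq C N \ip{\nu \mb{c}}{\mb{c}}, \qquad \Tr \nu \leq \norm{G} \norm{\eta}^2.
\]
Each $v_{\vec{\alpha}}$ of degree between $1$ and $N$ occurs here, and by \eqref{Frame} these vectors form a frame for $\mc{F}_N = \bigoplus_{k=1}^N \mc{H}^k$. So the map $\mb{c} \mapsto \sum c_{\vec{\alpha}} v_{\vec{\alpha}}$ has a right inverse on $\mc{F}_N$ of norm at most $C$. We obtain positive operators $\nu_N$ on $\mc{F}_N$, independent of $\zeta$, with $\sup_N \Tr \nu_N < \infty$ and
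\begin{equation}
\label{Level-N}
\norm{r(v)^\ast \zeta}^2 \leq N \ip{\nu_N v}{v}, \qquad v \in \mc{F}_N.
\end{equation}

Define operators from $\mc{E}$ to $\mc{E} \otimes \mc{F}$ by $\Gamma_k \zeta = \sum_{v \in B_k} r(v)^\ast \zeta \otimes v$ and $\Gamma = \sum_{k=1}^N \Gamma_k$. We have $\norm{\Gamma_k} \leq C$, and by Lemma~\ref{Lemma:Onto}, $\Gamma^\ast \Gamma \geq c N$ on $\mc{E} \cdot (1 - z_0)$. By the mirror image of \eqref{Commutation},
\[
\Gamma_k r(h)^\ast = (1 \otimes r(h)^\ast) \Gamma_{k+1}, \qquad \Gamma_k r(h) = (1 \otimes r(h)) \Gamma_{k-1} + q^k (r(h) \otimes 1) \Gamma_k.
\]
So for $T \in \mc{T}_0$, $\norm{\Gamma(\zeta \cdot T) - (1 \otimes J T^\ast J) \Gamma \zeta} \leq C_T \norm{\zeta}$, uniformly in $N$. Inequality \eqref{Level-N} says that $\ip{(1 \otimes Y) \Gamma \zeta}{\Gamma \zeta} \leq N \Tr(Y \nu_N)$ for all positive $Y$. Combining these facts,
\[
\omega_\zeta(T T^\ast) = \norm{\zeta \cdot T}^2 \leq C \Tr(T T^\ast J \nu_N J) + C_T \norm{\zeta}^2 / N.
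\]
Thus $\omega_\zeta$ is dominated on $\mc{T}$ by a weak-$\ast$ limit point of the functionals $C \Tr(\,\cdot\, J \nu_N J)$. It is then dominated by the restriction of that functional to the summand $\mc{B}$ of $\mc{T}^{\ast \ast}$.
\end{proof}

We will use the following consequence of the Powers--St{\o}rmer inequality $\norm{\phi_1^{1/2} - \phi_2^{1/2}}^2 \leq \norm{\phi_1 - \phi_2}$. For normal positive $\phi_1, \phi_2$, the support $S$ of $(\phi_1 - \phi_2)_+$ satisfies
\begin{equation}
\label{Separation}
\phi_1(1-S) + \phi_2(S) \leq \ip{\phi_1^{1/2}}{\phi_2^{1/2}}.
\end{equation}

\begin{Prop}
\label{Prop:Ends}
$e(\mc{P}) = e(\mc{A})$.
\end{Prop}

\begin{proof}
Clearly $e(\mc{P}) \leq e(\mc{A})$. Let $p = 1 - e(\mc{P})$, and suppose that $\chi = \omega_{w \cdot p} = \psi(p \,\cdot\, p)$ is not zero. By Lemma~\ref{Lemma:Abelian}, it suffices to derive a contradiction.

Let $\kappa = \chi^{1/2}$ and $\chi|_{\mc{M}} = \tau(h \,\cdot)$. Choose a spectral projection $g$ of $h$ such that $h g$ is bounded and non-zero. Then $g \kappa$ is a bounded vector. Let $a$ be the conditional expectation of $h g$ onto $\mc{P}' \cap \mc{M}$. Since $a$ commutes with $w$ and $p$,
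\begin{equation}
\label{Positive}
\ip{p w}{w \cdot a} = \chi(a) \geq \tau(h g a) = \tau(a^2) > 0.
\end{equation}
The element of minimal norm in the closed convex hull of the vectors $u^\ast \kappa u$, for $u \in \mc{P}$ unitary, represents a $\mc{P}$-central functional supported under $p$. So it is zero. The same argument in $L^2(\mc{B}) \oplus L^2(\mc{M})$ gives finitely supported probability measures $\mu_k$ on the unitary group of $\mc{P}$ with
\begin{equation}
\label{Means}
\int u^\ast \kappa u \,d\mu_k(u) \rightarrow 0, \qquad \int u^\ast h g u \,d\mu_k(u) \rightarrow a
\end{equation}
in the respective $L^2$-norms. Fix $\eps > 0$. Since $p \xi = 0$, there is a contraction $T \in \mc{T}_0$ with
\[
\norm{T \xi} \leq \eps, \qquad \norm{T w - p w} \leq \eps.
\]
We estimate the vectors $T w_n u^\ast \kappa$ in two ways.

\emph{Upper bound.} For a unitary $y \in \mc{P}$ we have $y \xi = \xi y$. So Lemma~\ref{Lemma:Wick}(b) gives
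\[
\ip{W(\zeta) T \xi}{y \xi} = \ip{\zeta}{y \cdot T^\ast + \sum_\alpha D(S_\alpha \xi y^\ast) \cdot R_\alpha}, \qquad \zeta \in \Falg.
\]
The left-hand side is at most $\eps \norm{\zeta}$, and the series converges uniformly in $y$. Take $y = w_n u$. Since $\psi(z_0) = 0$, the vector $w \cdot u T^\ast$ is fixed by $Q$. By Proposition~\ref{Prop:Dominated}, the vectors $w \cdot u T^\ast$, for $u \in \mc{P}$ unitary, therefore lie within $2 \eps$ of a dominated set.

Next, $w \cdot e(\mc{P})$ is within $\eps$ of a vector $\zeta_0$ such that $\omega_{\zeta_0}$ is dominated by a $\mc{P}$-central functional. Indeed, the right module $\mc{E}$ embeds in a multiple of $L^2(\mc{B})$, and the vectors $S \phi'^{1/2}$, with $S \in \mc{B}$ and $\phi'$ a $\mc{P}$-central functional, span a dense subspace of $L^2(\mc{B}) e(\mc{P})$. The vectors $\zeta_0 \cdot u T^\ast$ form a dominated set. Subtracting, we find vectors $\zeta_u$ and a normal functional $\nu$, independent of $u$, with
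\[
\norm{w \cdot p u T^\ast - \zeta_u} \leq 3 \eps, \qquad \omega_{\zeta_u \cdot T} \leq \nu.
\]
The functional $\omega_{w \cdot p u}$ is represented by $u^\ast \kappa u$. So by \eqref{Separation},
\begin{align*}
\norm{T u^\ast \kappa}^2 = \norm{w \cdot p u T^\ast}^2 &\leq 3 \eps + \abs{\ip{w \cdot p u}{\zeta_u \cdot T}} \\
&\leq 3 \eps + (1 + \norm{\nu}^{1/2}) \ip{u^\ast \kappa u}{\nu^{1/2}}^{1/2}.
\end{align*}
Replace $u$ by $u w_n$ and average. By \eqref{Means} and the concavity of the square root,
\begin{equation}
\label{Upper}
\limsup_{k \rightarrow \infty} \, \sup_n \int \norm{T w_n u^\ast \kappa}^2 \,d\mu_k(u) \leq 3 \eps.
\end{equation}

\emph{Lower bound.} Choose a bounded vector $\kappa_0$ with $\norm{\kappa - \kappa_0} \leq \eps$. Let $\delta_u = \ip{u^\ast \kappa u}{\psi^{1/2}}^{1/2}$. By \eqref{Separation}, there is a projection $S \in \mc{B}$, depending on $u$, with
\[
\norm{w \cdot S} \leq \delta_u, \qquad \norm{S u^\ast \kappa_0 - u^\ast \kappa} \leq \eps + \delta_u.
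\]
Apply \eqref{Cotlar} to $x = w$, the bounded vector $u^\ast \kappa_0$, and $\xi_n = w_n u^\ast g \kappa$. Each of the last two terms is at most $\beta(\kappa_0) \delta_u$. In the other two, replace $S u^\ast \kappa_0$ by $u^\ast \kappa$, and use
\[
\ip{u^\ast \kappa}{W(J \zeta) w_n u^\ast g \kappa} = \ip{\zeta}{w_n u^\ast h g u}, \qquad \zeta \in \mc{F}.
\]
The result is
\[
\abs{\lim_n \ip{T w_n u^\ast \kappa}{\xi_n} - \ip{T w}{w \cdot u^\ast h g u}} \leq 2 \beta(g \kappa) (\eps + \delta_u) + 2 \beta(\kappa_0) \delta_u.
\]
Integrate with respect to $\mu_k$ and let $k \rightarrow \infty$. By \eqref{Means}, $\int \delta_u \,d\mu_k \rightarrow 0$. Using \eqref{Upper} and $\norm{\xi_n} \leq 1$, we obtain
\[
\ip{p w}{w \cdot a} \leq \sqrt{3 \eps} + (2 \beta(g \kappa) + \norm{a}) \eps.
\]
Since $\eps$ was chosen after $g$ and $a$, this contradicts \eqref{Positive}.
\end{proof}

\subsection{A common central state}
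Write $e = e(\mc{A})$. All amenable extensions of $\mc{A}$ have the same ends, but might give them different weights. To choose canonical weights, we use an analog of the counting measure. The commutant of the left action of $\mc{M}$ on $L^2(\mc{B})$ has a canonical trace. Its restriction to the right action of $\mc{B}$ is a faithful normal trace $\Tr_{\mc{M}}$ on $\mc{B}$, not necessarily semifinite, with
\[
\Tr_{\mc{M}}(p) = \dim_{\mc{M}} \bigl( L^2(\mc{B}) p \bigr).
\]
Let $z$ be the supremum of the projections of finite trace. It is central. A left $\mc{B}$-submodule of $L^2(\mc{B})$ of finite dimension over $\mc{M}$ is contained in $z L^2(\mc{B})$.

\begin{Lemma}
\label{Lemma:Unique}
The functional $\phi((1-z) \,\cdot)$ is the same for all $\phi \in \mc{S}(\mc{A})$.
\end{Lemma}

\begin{proof}
Let $\phi, \phi' \in \mc{S}(\mc{A})$, and let $\phi - \phi' = \phi_+ - \phi_-$ be the Jordan decomposition. Both $\phi_\pm$ are $\mc{A}$-central, and they have the same density $h$ on $\mc{M}$. If $e_+$ is the support of $\phi_+$, then $\abs{\phi_+(x)} = \abs{(\phi - \phi')(x e_+)} \leq 2 \norm{x}_2$ for $x \in \mc{M}$. So $h \in L^2(\mc{A}' \cap \mc{M})$. Let $\phi_1 = \phi_+((1-z) \,\cdot)$, and let $h_1 \leq h$ be its density. By symmetry, it suffices to show that $h_1 = 0$.

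Put $g = (1+h)^{-1/2}$ and $\xi = g \phi_1^{1/2}$. This vector commutes with $\mc{A}$ and is bounded, with density $b = g h_1 g$ on $\mc{M}$. Let $p \in \mc{B}$ be the projection onto $(\xi \mc{B})^\perp$, and $S = b p$, so that $S \xi = 0$. For $\zeta \in \mc{E}$, let $\Lambda(\zeta)$ be the weak limit of the vectors $(W(\zeta_n) \xi) w_n$. It lies in $\overline{\mc{M} \xi}$. Apply \eqref{Cotlar} with $x = w$ and $\xi_n = \xi' w_n$, for an arbitrary bounded $\xi'$. It says that
\[
T \Lambda(w \cdot S) = \Lambda(T w \cdot S), \qquad T \in \mc{B}.
\]
So the left $\mc{B}$-module generated by $\Lambda(w \cdot S)$ is contained in $\overline{\mc{M} \xi}$. It has dimension at most $1$ over $\mc{M}$ and lies in $(1-z) L^2(\mc{B})$, so it is zero. Therefore
\[
0 = \ip{\Lambda(w \cdot S)}{\xi} = \ip{w \cdot S}{w \cdot b} = \psi(b p b).
\]
By Lemma~\ref{Lemma:Abelian}, $p b e = 0$.

Since $h \in L^2$, the vector $\kappa = g^{-1} \phi_-^{1/2}$ is defined. It is orthogonal to $\xi \mc{B}$, because $\phi_1$ and $\phi_-$ have orthogonal supports. It is fixed by $e$, which commutes with $g$. So $0 = \ip{b \kappa}{\kappa} = \tau(h_1 h) \geq \tau(h_1^2)$.
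\end{proof}

\begin{Prop}
\label{Prop:State}
There is a state $\phi_0 \in \mc{S}(\mc{A})$ which is $\mc{P}$-central for every amenable $\mc{P}$ with $\mc{A} \subset \mc{P} \subset \mc{M}$.
\end{Prop}

\begin{proof}
For $\phi \in \mc{S}(\mc{A})$ we have $\beta(\phi^{1/2}) = 1$, and so $\phi(p) = \norm{\phi^{1/2} p}^2 \leq \Tr_{\mc{M}}(p)$ for every projection $p$. By the preceding lemma,
\[
\phi = \phi^\flat + \Tr_{\mc{M}}(k_\phi \,\cdot), \qquad 0 \leq k_\phi \leq z e, \quad \Tr_{\mc{M}}(k_\phi) \leq 1,
\]
where $\phi^\flat$ does not depend on $\phi$. The operators $k_\phi$ form a convex subset $\mc{K}$ of $L^2(z \mc{B}, \Tr_{\mc{M}})$.

Let $\mc{P} \supset \mc{A}$ be amenable. Consider the densities on $z \mc{B}$ of the $\mc{P}$-central functionals, their spectral projections for the intervals $(t, \infty)$ with $t>0$, and the finite suprema of these. They form an increasing net of projections $p \in \mc{P}' \cap \mc{B}$ of finite trace. By Proposition~\ref{Prop:Ends}, its supremum is $z e$. By the Cauchy--Schwarz inequality, an $L^2$-convergent sequence $k_n \in \mc{K}$ also converges in $L^1$ provided that
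\begin{equation}
\label{Tight}
\lim_p \, \sup_n \Tr_{\mc{M}}(k_n (z e - p)) = 0.
\end{equation}
Since $z e - p$ commutes with $\mc{A}$, Lemma~\ref{Lemma:Abelian} shows that \eqref{Tight} holds for every sequence in $\mc{K}$. As $\mc{S}(\mc{A})$ is norm closed, $\mc{K}$ is closed in $L^2$. Let $k_0$ be its unique element of minimal norm, and $\phi_0$ the corresponding state. They do not depend on $\mc{P}$.

Choose convex combinations $k_n$ of the operators $u k_0 u^\ast$, for $u \in \mc{P}$ unitary, converging in $L^2$ to an operator $k$ which commutes with $\mc{P}$. Since $p$ commutes with $\mc{P}$, this sequence also satisfies \eqref{Tight}, and converges in $L^1$ for the same reason as above. The functional $\phi^\flat$ is $\mc{P}$-central, because $\mc{S}(\mc{P})$ is a non-empty subset of $\mc{S}(\mc{A})$. So $\phi^\flat + \Tr_{\mc{M}}(k \,\cdot)$ is $\mc{P}$-central. It is a norm limit of convex combinations of conjugates of $\phi_0$, so it restricts to $\tau$ on $\mc{M}$. Thus $k \in \mc{K}$ and $\norm{k}_2 \leq \norm{k_0}_2$. It follows that $k = k_0$.
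\end{proof}

\begin{Thm}
\label{Thm:Main}
Let $-1 < q < 1$, and let $\mc{H}_0$ be any real Hilbert space. Every diffuse amenable von Neumann subalgebra of $\Gamma_q(\mc{H}_0)$ is contained in a unique maximal amenable subalgebra. In particular, this holds for the von Neumann algebra of the $q$-Brownian motion.
\end{Thm}

\begin{proof}
Suppose first that $\mc{H}_0$ is separable. Choose a diffuse abelian $\mc{A}$ inside the given subalgebra, and take $\phi_0$ from Proposition~\ref{Prop:State}. The von Neumann algebra
\[
\mc{N} = \set{x \in \mc{M}: \phi_0(x T) = \phi_0(T x) \text{ for all } T \in \mc{B}}
\]
contains every amenable extension of $\mc{A}$. It is amenable by Lemma~\ref{Lemma:Amenable}.

In general, any countable subset of $\Gamma_q(\mc{H}_0)$ lies in the algebra of a separable subspace. Amenability of finite von Neumann algebras passes to subalgebras and to increasing unions. So any two amenable subalgebras with diffuse intersection generate an amenable algebra, and the result follows.
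\end{proof}

\begin{Cor}
Let $\mc{N} \subset \Gamma_q(\mc{H}_0)$ be maximal amenable.
\begin{enumerate}
\item
Every amenable $\mc{P}$ such that $\mc{P} \cap \mc{N}$ is diffuse is contained in $\mc{N}$.
\item
Every unitary $u$ such that $u \mc{N} u^\ast \cap \mc{N}$ is diffuse belongs to $\mc{N}$.
\end{enumerate}
If $\dim \mc{H}_0 \geq 2$, then $\Gamma_q(\mc{H}_0)$ is not generated by any sequence of amenable subalgebras in which consecutive terms have diffuse intersection.
\end{Cor}

\begin{proof}
The first statement is the theorem applied to $\mc{P} \cap \mc{N}$. In the second, the theorem gives $u \mc{N} u^\ast = \mc{N}$. An amenable algebra and a unitary normalizing it generate an amenable algebra, so $u \in \mc{N}$. The last statement follows from the first, since $\Gamma_q(\mc{H}_0)$ is not amenable \cite{Nou}.
\end{proof}

The second part contains the strong solidity theorems of \cite{Avs,DP} for these algebras.

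\appendix

\section{Nuclearity of the algebra of creation operators}
For finite-dimensional $\mc{H}_0$, the following is a consequence of Kuzmin's theorem \cite{Kuz}. The short argument below works in all dimensions. It follows the method of Nou \cite{Nou} and Wasilewski \cite{Was}.

\begin{Prop}
\label{Prop:Nuclear}
The $C^\ast$-algebra $\mc{T}$ is nuclear. Consequently, $\mc{B}$ is injective.
\end{Prop}

\begin{proof}
Let $\mc{C}$ be a $C^\ast$-algebra. By \eqref{Commutation}, any element of the algebraic tensor product of $\mc{T}_0$ and $\mc{C}$ is a finite sum
\[
x = \sum_{k,l \leq n} \ \sum_{u \in B_k,\, v \in B_l} \ell(u) \ell(v)^\ast \otimes b_{u,v}.
\]
Let $y_{k,l} \in B(\mc{H}^l, \mc{H}^k) \otimes \mc{C}$ be the matrix $[b_{u,v}]$. Since $g_k \leq C$, we have $\norm{x}_{\max} \leq C \sum \norm{y_{k,l}}$. In the Fock representation, the blocks $x_{k,l} = P_k x P_l$ are
\[
x_{k,l} = \sum_j m_{k-j,j} (y_{k-j,l-j} \otimes 1_{\mc{H}^j}) m_{l-j,j}^\ast.
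\]
By \eqref{Antipode}, this relation is inverted by
\[
y_{k,l} = \sum_j m_{k-j,j} (x_{k-j,l-j} \otimes \sigma|_{\mc{H}^j}) m_{l-j,j}^\ast.
\]
So $\norm{y_{k,l}} \leq C \norm{x}_{\min}$, and $\norm{x}_{\max} \leq C (n+1)^2 \norm{x}_{\min}$. Apply this to $(x^\ast x)^N$, for which $n$ is replaced by $2 N n$, and take the root of order $2N$. Letting $N \rightarrow \infty$ gives $\norm{x}_{\max} = \norm{x}_{\min}$. Finally, the second dual of a nuclear algebra is injective, and $\mc{B}$ is a direct summand of it.
\end{proof}

\end{document}
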